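# Minimax estimation of multivariate log-concave densities in linear time

Claude

*Autonomous unpublished manuscript*

**Abstract.** Log-concavity is a widely used shape constraint for density estimation. An estimator for this model should be as accurate as the data allow and cheap enough to compute in large samples. In one dimension, both goals can be met. In two or more dimensions, the estimators known to be nearly optimal have either no efficient implementation or a running time guarantee that is a high power of the sample size $n$. We remove this gap in every fixed dimension $d\ge2$. We triangulate the convex hull of half of the sample by inserting its points one at a time, and then fit minimum-variance weights that balance the local moments of the other half. The estimator takes $O(n)$ expected time. It attains the minimax rate $n^{-2/(d+4)}$ in total variation. It also attains the minimax rate $n^{-2/(d+1)}$ in squared Hellinger distance, with one extra logarithm when $d=2$. A second linear-time procedure returns a log-concave estimate, at a logarithmic cost in both rates.

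## 1 Introduction

### 1.1 Log-concave densities and their estimation

The log-concave densities on $\mathbb R^d$ include the Gaussian densities and the uniform densities on convex bodies. Their support may be curved and they may be discontinuous at its boundary, so an estimator must learn the geometry of the distribution together with its values.

The statistical side of the problem is well understood. Kim and Samworth (2016) showed that, for $d\ge2$, every estimator has worst-case squared Hellinger risk at least of order $n^{-2/(d+1)}$. They also showed that the maximum likelihood estimator (MLE) is within a factor $\log n$ of this bound when $d=2,3$. After work by Diakonikolas et al. (2017) and Carpenter et al. (2018), Kur et al. (2019) extended that conclusion to every $d$. For total variation, Kur et al. proved a lower bound of order $n^{-2/(d+4)}$ and matched it, up to logarithms, with a different estimator.

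### 1.2 Log-concave estimation in large samples

For $d=1$, optimal or nearly optimal rates are attainable in nearly linear time (Acharya et al., 2017; Compton and Li, 2026). For $d\ge2$, most work has concerned the MLE. Cule et al. (2010) gave an algorithm for it, and Rathke and Schnörr (2019) and Chen et al. (2021) improved its speed in practice. Axelrod et al. (2019) proved that it can be approximated in polynomial time, with a procedure that takes more than $n^4$ stochastic gradient steps. De et al. (2019) obtained a faster estimator with a polynomially worse rate. To our knowledge, it has remained open whether either minimax exponent can be attained in nearly linear time, even in the plane.

### 1.3 Contribution and outline

We show that linear time suffices for both exponents at once. Table 1 compares the results. Linear time is optimal, because the lower bounds above rule out any procedure that reads only $o(n)$ observations.

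| Estimator | Total variation | Squared Hellinger, $d\ge3$ | Time |
|---|---|---|---|
| De et al. (2019) | $\tilde O(n^{-1/(d+2)})$ | – | $\tilde O(n^{2-2/(d+2)})$ |
| MLE (Axelrod et al., 2019) | $\tilde O(n^{-1/(d+1)})$ | $\tilde O(n^{-2/(d+1)})$ | polynomial, above $n^4$ |
| Kur et al. (2019) | $\tilde O(n^{-2/(d+4)})$ | – | – |
| Theorem 3.1 | $O(n^{-2/(d+4)})$ | $O(n^{-2/(d+1)})$ | $O(n)$ |
| Theorem 3.2 (log-concave output) | $O((\frac{\log n}{n})^{2/(d+4)})$ | $O((\frac{\log n}{n})^{2/(d+1)})$ | $O(n)$ |

*Table 1: Risk and time guarantees in fixed dimension. The symbol $\tilde O$ hides logarithms.*

The main observation is that the incremental convex hull algorithm of Clarkson and Shor (1989) produces, as a by-product, a partition adapted to any log-concave density. We prove this with the cap covering theorem of Bárány and Larman (1988) and Bárány (1989). Pafis (2026) recently bounded the missing mass and the face numbers of random polytopes for general log-concave laws. We need a facet count weighted by the log-density at the vertices, and we derive it directly.

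Several other ingredients have precedents. Kur and Putterman (2022) used simplices spanned by the data for convex regression. Refining a partition near the faces of a polytope is standard in entropy bounds for convex functions (Gao and Wellner, 2017). Thresholds that grow with the resolution level are due to Delyon and Juditsky (1996), and our counting of cells follows Birman and Solomyak (1967).

Section 2 sets up the problem. Section 3 defines the estimators and states their guarantees. Section 4 summarizes, and the appendices contain the proofs.

## 2 Estimation framework

### 2.1 Model, losses, and cost

Fix $d\ge2$. For convenience we write the sample size as $2n$, with $n\ge d+1$, and split the sample into *landmarks* $X_1,\dots,X_n$ and *fitting points* $Y_1,\dots,Y_n$.

**Assumption 2.1.** The $2n$ observations are independent draws from an upper semicontinuous log-concave density $f$ on $\mathbb R^d$.

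Let $\mu$ be the distribution with density $f$. We use the losses $\|f-g\|_1$, which is twice the total variation distance, and $h^2(f,g)=\int(\sqrt f-\sqrt g)^2$. Volume is denoted by $|\cdot|$. Unless stated otherwise, the constants $c$ and $C$, and those hidden in $\lesssim$ and $O(\cdot)$, depend only on $d$.

We count operations in the real-number model. Arithmetic, comparisons, square roots, logarithms, and integer parts of numbers of size $O(n)$ have unit cost.

### 2.2 Two ways to summarize a cell

Suppose that $Z_1,\dots,Z_N$ are drawn from a density $g$, and let $Q$ be a bounded convex cell. The first summary is the affine function $\hat g_Q$ defined by
$$\int_Q\hat g_Q\,\ell=\frac1N\sum_{i:\,Z_i\in Q}\ell(Z_i)\qquad\text{for every affine }\ell. \tag{1}$$
Among all signed weights on $Q$ that balance these $d+1$ moments, $\hat g_Q$ has the smallest variance, in the spirit of Zubizarreta (2015). Its expectation is $\Pi_Qg$, the orthogonal projection of $g$ onto the affine functions in $L^2(Q)$.

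The second summary is a single point, the sample mean in the cell, together with the histogram height of the cell. Under log-concavity this height is, up to sampling error, a lower bound for the density at that point. We use the first summary to reach the minimax rates and the second to obtain a log-concave output.

## 3 Toward scalable and optimal estimation

### 3.1 Scalable basis calculation using a random triangulation

Let $P_i=\operatorname{conv}(X_1,\dots,X_i)$. Start with the simplex $P_{d+1}$. For $i=d+1,\dots,n-1$, add the simplex $\operatorname{conv}(S,X_{i+1})$ for every facet $S$ of $P_i$ that is visible from $X_{i+1}$. Almost surely this gives a triangulation $\mathcal T$ of $P_n$. Let $N_\sigma$ be the number of fitting points in $\sigma\in\mathcal T$.

We next subdivide each simplex. Identify it affinely with a simplex $\Delta$ of volume one, with barycentric coordinates $\lambda_0,\dots,\lambda_d$. For a power of two $m$, called the *level*, put $t_k=(k/m)^4$. Let $\mathcal Q_m$ consist of the cells
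$$Q=\{x\in\Delta:\ t_{k_a}\le\lambda_a(x)<t_{k_a+1},\ a=0,\dots,d\}$$
that have positive volume. These convex partitions are nested, and they are finer near the faces of $\Delta$.

A *box* of level $m$ is a set of the form $\{t_{k_b}\le\lambda_b\le t_{k_b+1}\text{ for all }b\ne a\}$, for some index $a$, that is contained in $\Delta$. We only use levels $m\ge m_0$, where $m_0=m_0(d)$ is fixed in Appendix B.

### 3.2 Scalable fitting using local balancing weights

Given $N\ge1$ points in $\Delta$, let $m_1$ be the smallest power of two that is at least $\max\{m_0,N^{1/(d+4)}\}$. For $m>m_1$ and $Q\in\mathcal Q_m$ with parent $Q'\in\mathcal Q_{m/2}$, define
$$\hat D_Q=(\hat g_Q-\hat g_{Q'})\mathbf 1_Q,\qquad \tau_m=N^{-1/2}(m/m_1)^{1/4}.$$
The local estimate starts from the weights at level $m_1$ and adds only the large corrections:
$$\hat g=\sum_{Q\in\mathcal Q_{m_1}}\hat g_Q\mathbf 1_Q+\sum_{m>m_1}\sum_{Q\in\mathcal Q_m}\hat D_Q\,\mathbf 1\{|Q|\ge1/N,\ \|\hat D_Q\|_2>\tau_m\}. \tag{2}$$

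### 3.3 Implementation

**Algorithm 1 (piecewise affine estimate).**

1. Build $\mathcal T$ and find the simplex, if any, that contains each $Y_j$.
2. For each $\sigma$ with $N_\sigma\ge1$, compute (2) from the fitting points in $\sigma$. Transport it back to $\sigma$ as a density and call the result $\hat g_\sigma$.
3. Put $\tilde f=\sum_\sigma(N_\sigma/n)(\hat g_\sigma)_+$ and return $\hat f=\tilde f/\int\tilde f$.

**Algorithm 2 (log-concave estimate).** Let $L=C_1\log n$, with $C_1=C_1(d)$ as in Appendix D.

1. Carry out step 1 of Algorithm 1.
2. In each $\sigma$, consider the boxes $R$ of all levels $m\ge m_0$ with $m^d\le N_\sigma$. If $R$ contains $N_R\ge L$ fitting points, let $z_R$ be their mean and set
$$y_R=\log\frac{N_R}{n|R|}-\sqrt{\frac L{N_R}},$$
where $|R|$ is the volume in the original coordinates.
3. Return the *poles* $(z_R,y_R)$. They represent the smallest log-concave function $\underline f$ with $\underline f(z_R)\ge e^{y_R}$ for all $R$, and hence the density $\check f=\underline f/\int\underline f$.

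If a normalizing integral is zero, we use the uniform density on $P_{d+1}$ instead. Both procedures are affine equivariant, and their tuning constants depend only on $d$.

### 3.4 Analysis of the worst-case risk

Put $\Lambda_n=\log n$ if $d=2$, and $\Lambda_n=1$ if $d\ge3$.

**Theorem 3.1.** *Under Assumption 2.1, Algorithm 1 takes $O(n)$ expected time, and*
$$\mathbb E\|\hat f-f\|_1\lesssim n^{-2/(d+4)},\qquad \mathbb E\,h^2(\hat f,f)\lesssim n^{-2/(d+1)}\Lambda_n.$$

**Theorem 3.2.** *Under Assumption 2.1, Algorithm 2 takes $O(n)$ expected time. With probability at least $1-1/n$ we have $\underline f\le f$ everywhere. Moreover,*
$$\mathbb E\|\check f-f\|_1\lesssim\Big(\frac{\log n}n\Big)^{2/(d+4)},\qquad \mathbb E\,h^2(\check f,f)\lesssim\Big(\frac{\log n}n\Big)^{2/(d+1)}\Lambda_n.$$

Appendices A and B prove the geometric and approximation results, and Appendices C and D prove the two theorems.

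The error has three sources: the mass outside $P_n$, the error in the masses of the simplices, and the error within each simplex. In total variation, the dominant contribution comes from the few large simplices created first. In Hellinger distance with $d\ge3$, it comes from the many simplices of mass about $1/n$ created last. When $d=2$, all scales contribute equally to our Hellinger bound, which explains $\Lambda_n$.

**Remark 1 (Form of the output).** Algorithm 1 returns a normalized density as a list of $O(n)$ polytopes with affine pieces. Algorithm 2 returns a tent function, the representation also used for the MLE (Cule et al., 2010). Evaluating $\underline f$ at a point is a linear program in $d+1$ variables and takes $O(n)$ time (Megiddo, 1984). The time bound in Theorem 3.2 does not include computing $\int\underline f$.

## 4 Summary

In fixed dimension, a multivariate log-concave density can be estimated in time proportional to the size of the data, at the minimax rate in total variation for $d\ge2$ and in Hellinger distance for $d\ge3$. One random triangulation supplies the required geometry, and the remaining computations are local.

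The results have limitations. The planar Hellinger bound exceeds the lower bound of Kim and Samworth (2016) by a logarithm, as does their bound for the MLE. The log-concave output costs logarithmic factors. The constants grow quickly with $d$, and we have not tested the procedures numerically. Finally, the guarantees assume that the model is correctly specified.

## Appendix A. The random triangulation

Write $f=Fe^{-\phi}$ with $F=\max f$, so that $\phi\ge0$ is convex. Put
$$K_t=\{\phi\le t\},\qquad \kappa=\frac{d-1}{d+1}.$$
For $t\ge1$, $K_t$ is a convex body. A *cap* of a convex body is its intersection with a closed halfspace. In this appendix, constants may also depend on an exponent $r\ge0$.

**Cap covering theorem** (Bárány and Larman, 1988; Bárány, 1989). *For every convex body $K\subset\mathbb R^d$ and $0<\varepsilon\le1$, there are at most $C\varepsilon^{-\kappa}$ caps, each of volume at most $C\varepsilon|K|$, such that every cap of volume at most $\varepsilon|K|$ lies in one of them.*

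This combines the economic cap covering with the bound $C\varepsilon^{2/(d+1)}|K|$ on the volume of the wet part. It is usually stated for $\varepsilon\le\varepsilon_0(d)$. For larger $\varepsilon$, the single cap $K$ suffices.

**Lemma A.1.**

(a) *For $t\ge1$, $F|K_t|\le et^d$.*

(b) *If $G$ is closed and convex, $\mu(G)>0$, $x_0\in G$ and $\phi(x_0)<\infty$, then $\mathbb E[e^{(\phi(X)-\phi(x_0))/2}\mid X\in G]\le2^d$ for $X\sim\mu$.*

*Proof.* (a) We have $F|K_1|\le e$, and shrinking $K_t$ by the factor $1/t$ toward a mode maps it into $K_1$.

(b) The map $x\mapsto(x+x_0)/2$ sends $G$ into itself. By convexity,
$$\int_Ge^{-\phi}\ge2^{-d}\int_Ge^{-\phi((x+x_0)/2)}dx\ge2^{-d}e^{-\phi(x_0)/2}\int_Ge^{-\phi/2}.\qquad\blacksquare$$

For a facet or simplex $S$, let $B_S=1+\max_S\phi$. The maximum is attained at a vertex. For a facet $S$ of $P_i$, let $\mu_S$ be the mass of the halfspace beyond $S$.

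**Lemma A.2.** *For $i\ge d+1$ and $0\le\gamma\le2$,*
$$\mathbb E\sum_{S\text{ facet of }P_i}B_S^r\mu_S^\gamma\lesssim i^{\kappa-\gamma}.$$

*Proof.* A generic tuple $x=(x_1,\dots,x_d)$ spans a hyperplane $H$ with closed sides $H^\pm$. Put $B(x)=1+\max_j\phi(x_j)$ and $\nu(x)=\min_\pm\mu(H^\pm)$. The expectation equals
$$\binom id\sum_\pm\int B(x)^r\mu(H^\pm)^\gamma(1-\mu(H^\pm))^{i-d}\prod_jf(x_j)\,dx.$$
With $\lambda=i/(2d+2)$, we have $u^\gamma(1-u)^{i-d}\lesssim i^{-\gamma}e^{-\lambda u}$ on $[0,1]$. It therefore suffices to show that
$$\int B(x)^re^{-\lambda\nu(x)}\prod_jf(x_j)\,dx\lesssim\lambda^{\kappa-d}. \tag{3}$$

We classify the tuples with $\prod_jf(x_j)>0$. Let $x_0$ minimize $\phi$ on $H$ and put $t=\lfloor\phi(x_0)\rfloor+2$. Let $s\ge1$ be the smallest integer with $\max_j\phi(x_j)\le t-1+s$. Let $\varepsilon(x)=\min_\pm|K_t\cap H^\pm|/|K_t|$ and $v_t=Fe^{-t}|K_t|$. A tuple of type $(t,s)$ satisfies
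$$B(x)\le t+s,\qquad\prod_jf(x_j)\lesssim(Fe^{-t})^de^{-s},\qquad\nu(x)\ge v_t\,\varepsilon(x).$$

By convexity, $x_0$ and the points $x_0+(x_j-x_0)/s$ lie in $K_t\cap H$. If $\varepsilon(x)\le\varepsilon\le1$, this section lies in one of the caps $G$ given by the cap covering theorem for $K_t$. Then every $x_j$ lies in $G+(s-1)(G-G)$. By John's theorem, this set has volume $\lesssim s^d|G|$. Hence the tuples of type $(t,s)$ with $\varepsilon(x)\le\varepsilon$ have Lebesgue measure
$$\lesssim\varepsilon^{-\kappa}(s^d\varepsilon|K_t|)^d=s^{d^2}|K_t|^d\varepsilon^{d-\kappa}.$$
Since $\varepsilon(x)\le1$, the bound also holds for $\varepsilon>1$.

Now use $e^{-\rho\varepsilon(x)}=\int_{\varepsilon(x)}^\infty\rho e^{-\rho\varepsilon}d\varepsilon$ with $\rho=\lambda v_t$. Type $(t,s)$ contributes to (3) at most a constant times
$$(t+s)^rs^{d^2}e^{-s}\,v_t^d(\lambda v_t)^{\kappa-d}=\lambda^{\kappa-d}(t+s)^rs^{d^2}e^{-s}v_t^\kappa.$$
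By Lemma A.1(a), $v_t\le t^de^{1-t}$. As $\kappa>0$, the sum over $t$ and $s$ converges. ∎

Write $p_\sigma=\mu(\sigma)$.

**Proposition A.3.**

(a) $\mathbb E\,\mu(\mathbb R^d\setminus P_n)\lesssim n^{-2/(d+1)}$.

(b) *For $M\ge1$ and $0<\theta\le1$, with constants that may depend on $\theta$,*
$$\mathbb E\sum_{\sigma\in\mathcal T}B_\sigma^r\,p_\sigma\min\{1,(Mp_\sigma)^{-\theta}\}\lesssim\begin{cases}M^{-\theta},&\theta<2/(d+1),\\ M^{-\theta}\log(eM),&\theta=2/(d+1),\\ M^{-2/(d+1)},&\theta>2/(d+1).\end{cases}$$

(c) *Step 1 of Algorithm 1 takes $O(n)$ expected time.*

*Proof.* (a) The missing mass is at most $\sum_S\mu_S$, summed over the facets of $P_n$. Apply Lemma A.2 and note that $1-\kappa=2/(d+1)$.

(b) Condition on $X_1,\dots,X_i$. A facet $S$ produces the simplex $\sigma=\operatorname{conv}(S,X_{i+1})$ with probability $\mu_S$, and then $p_\sigma\le\mu_S$. Apply Lemma A.1(b) to the halfspace beyond $S$, with $x_0$ a vertex of $S$. It shows that, given this event, $B_\sigma^r$ has expectation $\lesssim B_S^r$.

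By Lemma A.2, for $0\le\alpha\le1$ the simplices created at this step therefore satisfy
$$\mathbb E\sum_\sigma B_\sigma^rp_\sigma^\alpha\lesssim i^{\kappa-1-\alpha}.$$
The first simplex has $\mathbb EB_\sigma^r\lesssim1$, by Lemma A.1(b) with $G=\mathbb R^d$ and $x_0$ a mode. Taking $\alpha=1$ and $\alpha=1-\theta$ bounds the sum in (b) by a constant times $\sum_{i\ge1}i^{\kappa-2}\min\{1,(i/M)^\theta\}$. This gives the three cases.

(c) We use the conflict graph of Clarkson and Shor (1989). Each facet $S$ stores the list $\mathcal L_S$ of uninserted landmarks and fitting points beyond it. Each uninserted landmark stores the facets it sees. Initialization costs $O(n)$.

When $X_{i+1}$ is inserted, the fitting points in $\operatorname{conv}(S,X_{i+1})$ are found by scanning $\mathcal L_S$. Each new facet is built on a ridge shared by a visible facet $S$ and an invisible facet $S'$, and its list is a subset of $\mathcal L_S\cup\mathcal L_{S'}$. Apart from $O(1)$, the insertion thus costs a constant times the sum of $1+\#\mathcal L_S+\#\mathcal L_{S'}$ over the visible facets $S$ and their neighbors $S'$.

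Each facet has $d$ neighbors. Given $X_1,\dots,X_i$, the expected cost is therefore
$$\lesssim1+\sum_S\sum_{S'\sim S}\mu_S(1+n\mu_S+n\mu_{S'})\lesssim1+\sum_S(\mu_S+n\mu_S^2).$$
By Lemma A.2, the total expected cost is $\lesssim\sum_{i\le n}(1+ni^{\kappa-2})\lesssim n$. ∎

## Appendix B. Approximation on a simplex

For $Q\in\mathcal Q_m$, let $a$ be the first index that maximizes $k_a$, and use the coordinates $(\lambda_b)_{b\ne a}$. Some barycentric coordinate is always at least $1/(d+1)$, and the grid intervals have length at most $4/m$. Hence $\lambda_a\ge1/(d+1)-4/m$ on $Q$. We choose $m_0$ so large that, for $m\ge m_0$,
$$\lambda_a\ge c_0:=\frac1{2d+2}\qquad\text{whenever }0\le\lambda_b\le t_{k_b+2d}\text{ for all }b\ne a. \tag{4}$$

Grid intervals that meet $[c_0,1]$ have length $\gtrsim1/m$. So only $O(1)$ cells share the same $a$ and $(k_b)_{b\ne a}$. Consequently,
$$\#\mathcal Q_m\lesssim m^d,\qquad|Q|^{1/2}\lesssim m^{-d/2}\Big(\frac{k_b+1}m\Big)^{3/2}\quad\text{for each }b\ne a. \tag{5}$$

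Put $k_*=\min_{b\ne a}k_b$. Call $Q$ *interior* if $k_*\ge k_0$, where $k_0=k_0(d)$ is a large constant. For an interior cell, let $Q^*=\prod_{b\ne a}[t_{k_b-1},t_{k_b+2}]$, so that $Q\subset Q^*\subset\Delta$. We write $\operatorname{osc}$ for the supremum minus the infimum.

**Lemma B.1.** *Let $\psi:\Delta\to[0,B]$ be convex, with $B\ge1$, and let $m\ge m_0$. There are numbers $e_Q$, for $Q\in\mathcal Q_m$, with the following properties.*

(a) *If $Q$ is not interior, then $e_Q=1$. If $Q$ is interior, some affine $\ell$ satisfies $\sup_{Q^*}|\psi-\ell|+(\operatorname{osc}_{Q^*}\psi)^2\le e_Q$.*

(b) *The numbers $s_Q=|Q|^{1/2}e_Q$ satisfy $\sum_Qs_Q\lesssim B^2m^{d/2-2}$ and $\max_Qs_Q\lesssim B^2m^{-d/2-1}$.*

(c) *The cells with $\operatorname{osc}_Q\psi>1$ have total volume $\lesssim(B/m)^4$.*

*Proof.* There are $O(m^{d-1})$ cells that are not interior, and each has $|Q|^{1/2}\lesssim m^{-d/2-3/2}$. They are therefore consistent with (b).

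For $k\ge k_0$, put $\rho_k=d(t_{k+2}-t_k)\lesssim k^3/m^4$ and $I_k=[t_k-\rho_k,t_k+\rho_k]$. If $k_0$ is large, then $\rho_k\le t_k/2$ and $I_k\subset[t_{k-4d},t_{k+2d}]$. In particular, the intervals $I_k$ have bounded overlap.

Let $Q$ be interior. Let $x^0=(t_{k_b})_{b\ne a}$, let $\ell$ be a supporting affine function of $\psi$ at $x^0$, and let $\mathbf e_b$ be the coordinate vectors. Define
$$V_b=\psi(x^0+\rho_{k_b}\mathbf e_b)+\psi(x^0-\rho_{k_b}\mathbf e_b)-2\psi(x^0).$$
The set $Q^*$ lies in the convex hull of the $2d$ points $x^0\pm\rho_{k_b}\mathbf e_b$. Hence $0\le\psi-\ell\le\sum_bV_b$ on $Q^*$, and (a) holds with $e_Q=\sum_bV_b+(\operatorname{osc}_{Q^*}\psi)^2$.

On a line in direction $\mathbf e_b$, the function $\psi$ is a convex function $\chi:[0,T]\to[0,B]$ of $\lambda_b$. By (4), all the points used above have $\lambda_b\le T-c_0$. In that range, $-B/t\le\chi'(t)\le B/c_0$. These slope bounds and integration by parts give
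$$V_b+\operatorname{osc}_{Q^*}\psi\lesssim B/k_*,\qquad\int_{(0,T-c_0]}t\,\chi''(dt)\lesssim B. \tag{6}$$
The first bound and (5) give the bound on $\max_Qs_Q$. The first bound also shows that $\operatorname{osc}_Q\psi>1$ requires $k_*\lesssim B$, which proves (c).

It remains to bound the sum. We have $V_b\le\rho_{k_b}\chi''(I_{k_b})$, so (5) gives
$$|Q|^{1/2}V_b\lesssim m^{-d/2-1}(k_b/m)^{9/2}\chi''(I_{k_b})\lesssim m^{-d/2-1}\int_{I_{k_b}}t\,\chi''(dt).$$
Sum over $k_b$ using (6), and then over the $O(m^{d-1})$ lines. The result is $O(Bm^{d/2-2})$. Finally, over the interior cells,
$$\sum_Q|Q|^{1/2}(\operatorname{osc}_{Q^*}\psi)^2\lesssim B^2m^{d/2-1}\sum_{k=1}^m(k/m)^{3/2}k^{-2}\lesssim B^2m^{d/2-2}.\qquad\blacksquare$$

Let $g$ be the density on $\Delta$ proportional to $e^{-\psi}$. Then
$$g\le A:=eB^d,\qquad\|g-\Pi_Qg\|_{L^2(Q)}\le s_Q\sup_Qg. \tag{7}$$
For the first bound, shrink $\Delta$ by the factor $1/B$ toward any point $x$. On the resulting set, $g\ge g(x)/e$. For the second, on an interior cell write $g=e^{-u}\sup_Qg$ with $u=\psi-\inf_Q\psi$, and use $|e^{-u}-1+u|\le u^2/2$. On the other cells, compare $g$ with zero.

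We also need one summation. Put
$$\beta=\frac6{2d+5}.$$
Then $\beta\le4/(d+4)$. Moreover, $\beta=2/(d+1)$ if $d=2$, and $\beta>2/(d+1)$ if $d\ge3$. For real $N\ge1$, with $m_1$ and $\tau_m$ as in Section 3.2,
$$\sum_{m\ge m_1}\min\{\tau_mm^{d/2-2},\,m^{-3}\}^{1/2}\lesssim N^{-\beta/2}, \tag{8}$$
where $m$ runs over powers of two. Indeed, if $d\le3$, the first entry of the minimum decreases geometrically from a value of order $N^{-4/(d+4)}$. If $d\ge4$, it is at most $N^{-1/2}m^{d/2-7/4}$, which increases geometrically and equals $m^{-3}$ at $m=N^{2/(2d+5)}$.

## Appendix C. Proof of Theorem 3.1

**Lemma C.1.** *Let $g$ be as in (7), and compute (2) from $N\ge1$ independent draws from $g$. Then*
$$\mathbb E\|\hat g_+-g\|_1\lesssim B^CN^{-2/(d+4)},\qquad\mathbb E\,h^2(\hat g_+,g)\lesssim B^CN^{-\beta}.$$

*Proof.* Let $w$ be the function that equals $\sup_Qg$ on each $Q\in\mathcal Q_{m_1}$. It takes a constant value $w_Q\le A$ on every cell $Q$ of level at least $m_1$. Define $\|u\|_w^2=\int u^2/w$ and $D_Q=(\Pi_Qg-\Pi_{Q'}g)\mathbf 1_Q$. By (7) and Lemma B.1(b),
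$$g=\sum_{Q\in\mathcal Q_{m_1}}(\Pi_Qg)\mathbf 1_Q+\sum_{m>m_1}\sum_{Q\in\mathcal Q_m}D_Q\quad\text{in }L^2,\qquad\|D_Q\|_2\le w_Q(s_Q+s_{Q'}).$$

*Sampling error.* By John's theorem, an orthonormal basis of the affine functions on a convex cell $Q$ is bounded by $C|Q|^{-1/2}$ on $Q$. Each coefficient of $\hat g_Q$ in this basis is a sample mean with variance at most $w_Q/N$. The error at level $m_1$ thus has expected squared $w$-norm
$$\lesssim m_1^d/N\lesssim N^{-4/(d+4)}. \tag{9}$$

For $m>m_1$, put $\xi_Q=\|\hat D_Q-D_Q\|_2$ and $q=4d+6$. If $|Q|\ge1/N$, Rosenthal's inequality applied to the coefficients on $Q$ and $Q'$ gives
$$\mathbb E\xi_Q^q\lesssim(w_Q/N)^{q/2}+N^{1-q}w_Q|Q|^{1-q/2}\lesssim B^Cw_QN^{-q/2}.$$
Let $\eta_Q=\xi_Q\mathbf 1\{|Q|\ge1/N,\ \xi_Q>\tau_m/2\}$. Since $\eta_Q^2\le(2/\tau_m)^{q-2}\xi_Q^q$, we obtain
$$\sum_{Q\in\mathcal Q_m}\mathbb E\eta_Q^2/w_Q\lesssim B^C\frac{m^d}N\Big(\frac{m_1}m\Big)^{d+1}\lesssim B^CN^{-4/(d+4)}\frac{m_1}m. \tag{10}$$

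*Thresholding error.* Let $\tilde D_Q$ be the term of (2) that belongs to $Q$. We claim that
$$\|\tilde D_Q-D_Q\|_2\lesssim\eta_Q+\min\{\|D_Q\|_2,A\tau_m\}.$$
There are three cases.

- If $|Q|<1/N$, the term is dropped, and $\|D_Q\|_2\lesssim A|Q|^{1/2}\le A\tau_m$.
- If $|Q|\ge1/N$ and $\xi_Q\le\tau_m/2$, a kept term has error $\xi_Q\le\min\{\|D_Q\|_2,\tau_m\}$. A dropped term has error $\|D_Q\|_2\le3\tau_m/2$.
- Otherwise the error is at most $\tau_m+\xi_Q\le3\eta_Q$.

Each cell has at most $2^{d+1}$ children, so Lemma B.1(b) gives
$$\sum_{Q\in\mathcal Q_m}\frac{\min\{\|D_Q\|_2,A\tau_m\}^2}{w_Q}\le\sum_{Q\in\mathcal Q_m}(s_Q+s_{Q'})\min\{\|D_Q\|_2,A\tau_m\}\lesssim B^C\min\{m^{-3},\tau_mm^{d/2-2}\}.$$
The cells of one level are disjoint. The triangle inequality across levels, together with (8), (9) and (10), now yields $\mathbb E\|\hat g-g\|_w^2\lesssim B^CN^{-\beta}$.

*Hellinger loss.* On a cell of $\mathcal Q_{m_1}$ with $\operatorname{osc}\psi\le1$,
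$$(\sqrt{\hat g_+}-\sqrt g)^2\le(\hat g-g)^2/g\le e(\hat g-g)^2/w.$$
On the remaining cells, the left side is at most $|\hat g-g|\le w+(\hat g-g)^2/w$. By Lemma B.1(c), the integral of $w$ over these cells is $\lesssim B^Cm_1^{-4}\le B^CN^{-4/(d+4)}$. This proves the Hellinger bound.

*Total variation loss.* We have $\|u\|_1\le A^{1/2}\|u\|_w$. By (9) and (10), level $m_1$ and the terms $\eta_Q$ therefore contribute $\lesssim B^CN^{-2/(d+4)}$ in expectation. The remaining error is
$$\lesssim\sum_{m>m_1}\sum_{Q\in\mathcal Q_m}|Q|^{1/2}\|D_Q\|_2\lesssim B^C\sum_{m>m_1}m^{-2}\lesssim B^CN^{-2/(d+4)}.$$
Taking the positive part cannot increase the error. ∎

*Proof of Theorem 3.1.* Condition on the landmarks and put $\hat p_\sigma=N_\sigma/n$. Given $N_\sigma$, the fitting points in $\sigma$ are independent with density $g_\sigma=f\mathbf 1_\sigma/p_\sigma$. Both losses are affine invariant, so Lemma C.1 applies with $B=B_\sigma$.

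The contributions of $\sigma$ to $\|\tilde f-f\|_1$ and to $h^2(\tilde f,f)$ are at most
$$\hat p_\sigma\|(\hat g_\sigma)_+-g_\sigma\|_1+|\hat p_\sigma-p_\sigma|\qquad\text{and}\qquad2\hat p_\sigma h^2((\hat g_\sigma)_+,g_\sigma)+2(\sqrt{\hat p_\sigma}-\sqrt{p_\sigma})^2,$$
respectively. Since $N_\sigma$ is binomial, for $0<\theta<1$ we have
$$\mathbb EN_\sigma^{1-\theta}/n\le p_\sigma\min\{1,(np_\sigma)^{-\theta}\},$$
$$\mathbb E|\hat p_\sigma-p_\sigma|\le2p_\sigma\min\{1,(np_\sigma)^{-1/2}\},\qquad\mathbb E(\sqrt{\hat p_\sigma}-\sqrt{p_\sigma})^2\le2p_\sigma\min\{1,(np_\sigma)^{-1}\}.$$
Each conditional risk of $\tilde f$ is therefore at most a constant times
$$\mu(\mathbb R^d\setminus P_n)+\sum_\sigma B_\sigma^Cp_\sigma\min\{1,(Mp_\sigma)^{-\theta}\} \tag{11}$$
with $M=n$. Here $\theta=2/(d+4)$ for the $L^1$ loss and $\theta=\beta$ for the squared Hellinger loss. Proposition A.3 now gives the stated rates for $\tilde f$.

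Normalizing at most doubles the distances $\|\cdot\|_1$ and $h$. This is because $|1-\int\tilde f|\le\|\tilde f-f\|_1$ and $|1-(\int\tilde f)^{1/2}|\le h(\tilde f,f)$.

For the running time, step 1 is covered by Proposition A.3(c). In a simplex with $N$ points, (5) shows that only levels with $m^d\lesssim N$ enter (2). These levels have $O(N)$ cells in total. The cells can be stored in arrays indexed by $a$, by $(k_b)_{b\ne a}$, and by the $O(1)$ possible values of $k_a$.

Each point is placed in its finest cell by computing $k_b=\lfloor m\lambda_b^{1/4}\rfloor$. Counts and coordinate sums are passed from children to parents, and the kept corrections are accumulated from parents to children. Each cell has at most $2d+2$ facets, so solving (1) or integrating the positive part of an affine function on it takes $O(1)$ time. Steps 2 and 3 thus cost $O(\sum_\sigma N_\sigma)=O(n)$. ∎

## Appendix D. Proof of Theorem 3.2

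For each omitted index $a$, counts and coordinate sums are aggregated over nested grids with $O(N_\sigma)$ boxes in total. With Proposition A.3(c), this gives the running time. For the remaining claims, condition on the landmarks.

*A concentration event.* Consider all simplices of $\mathcal T$ and all their boxes of levels $m$ with $m^d\le n$. There are $O(n^{d+2})$ such sets $R$. Let $N_R$ count the fitting points in $R$. If $C_1$ is large enough, then with probability at least $1-1/n$ all these sets satisfy the following.

1. If $M_R:=\max\{N_R,n\mu(R)\}\ge L$, then $\big|\log\frac{N_R}{n\mu(R)}\big|\le\frac12\sqrt{L/M_R}$.
2. If $R$ is a box with $N_R\ge L$, consider $\log f$ and the $d$ coordinates of $R$ rescaled to $[0,1]$. Their sample means over $R$ are within $\frac12\sqrt{L/N_R}$ of their expectations given $Y\in R$.

Both statements follow from Bernstein's inequality and a union bound. For the second we condition on $N_R$ and use Lemma A.1(b), which shows that $\phi(Y)-\min_R\phi$ is subexponential with a constant depending only on $d$. We work on this event. Its complement adds at most $2/n$ to either risk.

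*The poles lie below $f$.* Concavity and statement 2 give
$$\log f(z_R)\ge\frac1{N_R}\sum_{Y_j\in R}\log f(Y_j)\ge\mathbb E[\log f(Y)\mid Y\in R]-\tfrac12\sqrt{L/N_R}.$$
By Jensen's inequality, the expectation is at least $\log(\mu(R)/|R|)$. Statement 1 then gives $\log f(z_R)\ge y_R$. Since $f$ is log-concave, $\underline f\le f$.

*A bound on each cell.* Fix $\sigma$ and use the notation of Appendix B, with $\psi=\phi|_\sigma$ and $B=B_\sigma$. On $\sigma$, put $u=1-\underline f/f\in[0,1]$. Define
$$\tau^2=\frac L{np_\sigma},\qquad\delta_Q^2=\frac{\tau^2}{|Q|\min\{1,\sup_Qg\}}.$$
We claim that, for every cell $Q$ of every level $m\ge m_0$,
$$u\lesssim e_Q+\delta_Q\quad\text{on }Q. \tag{12}$$

We may assume that $e_Q+\delta_Q$ is below a small constant. Then $Q$ is interior, and $\log f$ oscillates by at most $\sqrt{e_Q}\le1$ on $Q^*$. Let $\ell$ be an affine function with $|\log f-\ell|\le e_Q$ on $Q^*$.

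Consider the $2^d$ corner boxes $R$ of $Q^*$, whose indices are $k_b\pm1$. In $\Delta$, each has volume $\gtrsim|Q|$, so $n\mu(R)\gtrsim L/\delta_Q^2$. By (5), we also have $np_\sigma\gtrsim m^dL/\delta_Q^2$. Statement 1 now shows that $N_\sigma\ge m^d$, that $N_R\ge L$, and that $\sqrt{L/N_R}\lesssim\delta_Q$. In particular, every corner box supplies a pole.

Let $c_R$ be the center of $R$. Jensen's inequality for the uniform distribution on $R$ gives $\log(\mu(R)/|R|)\ge\ell(c_R)-e_Q$.

The conditional density on $R$ is within a factor $e^{\sqrt{e_Q}}$ of uniform. By statement 2, $|z_R-c_R|\lesssim\sqrt{e_Q}+\delta_Q$ in the rescaled coordinates. As $\operatorname{osc}_R\ell\lesssim\sqrt{e_Q}$, it follows that $|\ell(z_R)-\ell(c_R)|\lesssim e_Q+\delta_Q$. Hence
$$y_R\ge\ell(z_R)-C(e_Q+\delta_Q).$$

For $x\in Q$, each closed orthant with vertex $x$ contains one of the $2^d$ points $z_R$. No hyperplane can strictly separate $x$ from these points, so $x$ lies in their convex hull. Concavity of $\log\underline f$ gives
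$$\log\underline f(x)\ge\ell(x)-C(e_Q+\delta_Q)\ge\log f(x)-(C+1)(e_Q+\delta_Q).$$
This proves (12).

*Summing over cells.* Suppose that $\tau\le1$, and define $m_1$ as in Section 3.2 with $N=\tau^{-2}$. Applying (12) at level $m_1$ gives
$$\int_\Delta gu\lesssim A\sum_{Q\in\mathcal Q_{m_1}}|Q|^{1/2}(s_Q+\tau)\lesssim B^C(m_1^{-2}+\tau m_1^{d/2})\lesssim B^CN^{-2/(d+4)}.$$

For the Hellinger loss, start from $\mathcal Q_{m_1}$ and replace a cell by its children whenever $s_Q>\tau$. This process stops, by Lemma B.1(b). On each final cell, (12) gives $\int_Qgu^2\lesssim A(s_Q^2+\tau^2)\le2A\tau^2$. At level $m$,
$$\tau^2\,\#\{Q:s_Q>\tau\}\le\min\Big\{\tau\sum_Qs_Q,\ \sum_Qs_Q^2\Big\}.$$
Since $\tau\le\tau_m$, Lemma B.1(b) and (8) yield
$$\int_\Delta gu^2\lesssim B^C\Big(\tau^2m_1^d+\sum_{m\ge m_1}\min\{\tau m^{d/2-2},m^{-3}\}\Big)\lesssim B^CN^{-\beta}.$$
If $\tau>1$, both integrals are at most one.

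On $\sigma$ we have $f-\underline f=fu$ and $(\sqrt f-\sqrt{\underline f})^2\le fu^2$. Thus $\|f-\underline f\|_1$ and $h^2(f,\underline f)$ are bounded by a constant times (11), with $M=n/L$ and the same two values of $\theta$. We may assume that $M\ge1$, since otherwise $n$ is bounded and the risk bounds are trivial. Proposition A.3 and the normalization argument of Appendix C complete the proof. ∎
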